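\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\tr}{\operatorname{tr}}

\title{\bf The Constrained Rank:\\ Sharp Row Sampling for Constrained Least-Squares Regression}
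\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how many data points a coreset for constrained least-squares regression needs when the constraints are taken into account. We define a \emph{constrained rank} $k_*$, which never exceeds the rank of the data and can be exponentially smaller. For every constraint set, $O(k_*\log k_*/\epsilon^2)$ rows sampled without seeing the targets form a coreset. For every data matrix and every symmetric convex constraint set, $k_*$ also gives a lower bound, up to logarithmic factors. For sparse and low-rank constraints our sampling bound is sharp up to a constant. In particular, $O(\epsilon^{-2}s\log s\log(2d/s))$ random rows of a bounded orthonormal matrix have the restricted isometry property of order $s$, and $O(\epsilon^{-2}sN\log N\log(2N/s))$ random Pauli measurements have it for $N\times N$ matrices of rank $s$. We prove matching lower bounds for both.
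\end{abstract}

\section{Introduction}

A coreset for a regression problem is a small weighted subset of the data on which the problem can be solved almost as well as on all of it. Boutsidis, Drineas and Magdon-Ismail~\cite{BDM13} showed, by spectral sparsification~\cite{BSS12}, that $O(k/\epsilon^2)$ points suffice for least squares under arbitrary constraints, where $k$ is the rank of the data matrix. They were motivated by complex constraints, for which a smaller problem is much cheaper to solve, and they asked how small a coreset can be. Without constraints the question is now well understood, both when the targets are hidden from the construction~\cite{DMM06,CP19} and when they are known~\cite{LW26}.

The bound of~\cite{BDM13} holds for every constraint set because it makes no use of the constraints. For the most common ones (an $\ell_1$ ball, sparse vectors, low-rank matrices) the rank $k$ is often as large as the number of data points, and the bound then says nothing. We identify the quantity that takes the place of the rank, and we prove a sampling theorem that loses one logarithmic factor, which sampling cannot avoid. The theorem also closes the gap between the upper and lower bounds for the restricted isometry property of subsampled orthonormal matrices, a question that goes back to Cand\`es and Tao~\cite{CT06}.

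\subsection{Problem Setup}

Let $\bA\in\R^{n\times d}$ have nonzero rows $\ba_i$, let $\bb\in\R^n$, and let $\cD\subseteq\R^d$. Let $\bx_{opt}$ minimize $\|\bA\bx-\bb\|^2$ over $\cD$, with minimum value $\OPT$. A coreset of size $r$ is given by a row-sampling matrix $\bS\in\R^{r\times n}$ and a positive diagonal matrix $\bD\in\R^{r\times r}$. Let $\tilde\bx_{opt}$ be any minimizer of $\|\bD\bS(\bA\bx-\bb)\|^2$ over $\cD$; we assume that the minima are attained. The goal is
\begin{equation}\label{eq:goal}
\|\bA\tilde\bx_{opt}-\bb\|^2\le(1+\epsilon)\,\OPT+\Delta ,
\end{equation}
where $0<\epsilon\le1$ and $\Delta\ge0$. For sparse and low-rank constraints we will take $\Delta=0$. If $\cD$ has an interior point, then $\Delta=0$ forces exact recovery of noiseless targets, which takes $k$ rows, so a positive $\Delta$ is needed to go below the rank. A construction is \emph{$\bb$-agnostic} if it chooses $\bS$ and $\bD$ without seeing $\bb$.

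Throughout, $\|\cdot\|$ is the Euclidean norm, $\xi_1,\xi_2,\dots$ are independent uniform signs, and $c,C$ are positive absolute constants that may change from line to line. The Appendix states the standard facts (F1)--(F7) that we use.

\subsubsection{The Constrained Rank}

The constraints enter through the normalized differences of feasible fits,
\[
\cF(\cD,\Delta)=\Big\{\bA\bz\big/\sqrt{\|\bA\bz\|^2+\Delta}\ :\ \bz\in\cD-\cD,\ \|\bA\bz\|^2+\Delta>0\Big\}.
\]
More generally, let $\cF$ be any subset of the unit ball of $\R^n$, and put $h(\by)=\sup_{\bff\in\cF}|\bff\cdot\by|$. Given positive probabilities $p_1,\dots,p_n$, let $\bu_i=\be_i/\sqrt{p_i}$, where $\be_i$ is the $i$th basis vector. An \emph{adaptive sum} is a finite sum
\[
\bm=\sum_t\xi_t\,c_t\,\bu_{i_t},
\]
in which the coefficient $c_t$ and the index $i_t$ are functions of $\xi_1,\dots,\xi_{t-1}$. Its \emph{variance} is $V(\bm)=\E\sum_tc_t^2$. The \emph{width} $w=w(\cF,p)$ is the least number such that
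\begin{equation}\label{eq:width}
\E\,h(\bm)\le w\sqrt{V(\bm)}\qquad\text{for all adaptive sums }\bm .
\end{equation}
The \emph{sensitivity} is $\sigma=\max_ih(\bu_i)^2$. Sums with one term show that $\sigma\le w^2$. We set
\[
K=w^2\log(2+\sigma),\qquad\qquad k_*=\inf_p\,w(\cF,p)^2 ,
\]
and we call $k_*$ the \emph{constrained rank} when $\cF=\cF(\cD,\Delta)$.

Suppose that $\cD\subseteq\{\bx:\bx^{\top}\mathbf Q\bx\le\Delta\}$ for some $\mathbf Q\succeq0$, and let $\mathbf G=\bA^{\top}\bA+\mathbf Q/4$. Then $h(\by)^2\le\by^{\top}\bA\mathbf G^{\dagger}\bA^{\top}\by$. Choosing $p_i\propto\ba_i^{\top}\mathbf G^{\dagger}\ba_i$ gives $k_*\le\tr(\bA\mathbf G^{\dagger}\bA^{\top})$. So $k_*$ is at most the ridge effective dimension of every enclosing ellipsoid, and $\mathbf Q=0$ gives $k_*\le k$.

\subsection{Our contributions}

Table~\ref{tab:1} lists our coreset sizes. None of them involves $n$ or $k$ explicitly.

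\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l l|}
\hline
Constraint set & \multicolumn{2}{c|}{Coreset size}\\
\hline\hline
Arbitrary & $O(k_*\log(2+k_*)/\epsilon^2)$ & [Thm.~\ref{thm:reg}]\\
Convex & $O(k_*\log(2+k_*)+k_*/\epsilon)$ & [Thm.~\ref{thm:reg}]\\
$\ell_1$ ball of radius $R$, with $\kappa=\mu R^2/\Delta$ & $O(\kappa\log(2d)\,(\log(2+\kappa)+1/\epsilon))$ & [Thm.~\ref{thm:ex}]\\
$s$-sparse vectors, $\Delta=0$ & $O(\mu s\log(2\mu s)\log(2d/s)/\epsilon^2)$ & [Thm.~\ref{thm:ex}]\\
$N\times N$ matrices of rank $s$, $\Delta=0$ & $O(\mu s\log(2\mu s)\log(2N/s)/\epsilon^2)$ & [Thm.~\ref{thm:ex}]\\
\hline
\end{tabular}
\caption{Sizes of $\bb$-agnostic coresets that satisfy Eqn.~(\ref{eq:goal}) with probability $0.9$. For vectors $\mu=\sum_i\|\ba_i\|_\infty^2$; for matrices the spectral norm replaces $\|\cdot\|_\infty$. The last two rows assume the restricted eigenvalue condition of Theorem~\ref{thm:ex}.}
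\label{tab:1}
\end{table}

\subsubsection{Constrained Linear Regression (Section~\ref{sec:reg})}
Our main tool, Theorem~\ref{thm:main}, says that $O(K/\epsilon^2)$ sampled rows preserve the squared norms of all vectors in $\cF$ to within $\epsilon$. Theorem~\ref{thm:reg} derives the coresets from it. Without constraints this is the $O(k\log k)$ bound for leverage score sampling, so the theorem extends that bound to all constraint sets. Gaussian sketches, which mix rows instead of selecting them, adapt to the constraints through the Gaussian width; see Pilanci and Wainwright~\cite{PW15}. For row sampling, the closest work is by Gajjar, Kumar, Makkar, Musco and Zhou~\cite{GKMMZ26}, who use $O(d_{\mathrm{eff}}\log d/\epsilon^2)$ rows, where $d_{\mathrm{eff}}$ is an effective dimension of the constraint set.

\subsubsection{Sparse and Low-Rank Constraints (Section~\ref{sec:ex})}
For sparse vectors, Theorem~\ref{thm:main} is a restricted isometry theorem. The bound $O(s\log^6d)$ of~\cite{CT06} for random rows of a bounded orthonormal matrix was improved in~\cite{RV08,CGV13,Bou14}, and then by Haviv and Regev~\cite{HR16} to $O(s\log^2s\log d)$ for constant $\epsilon$. The best bound known to us is $O(\epsilon^{-2}s\log^2(s/\epsilon)\log d)$, from~\cite{BDJR21}. B{\l}asiok, Lopatto, Luh, Marcinek and Rao~\cite{BLLMR23} proved that $\Omega(s\log s\log(d/s))$ uniformly sampled rows of the Walsh matrix are necessary when $s$ and $d/s$ are at least polylogarithmic. Theorem~\ref{thm:rip} attains this lower bound. For Pauli measurements it reduces the factor $\log^6N$ of Liu~\cite{Liu11} to $\log N\log(2N/s)$.

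\subsubsection{Lower Bounds (Section~\ref{sec:lower})}
Theorem~\ref{thm:inst} shows that, for every $\bA$ and every symmetric convex $\cD$, the constrained rank is within logarithmic factors of the best constant in a size bound of the form $\mathrm{const}/\epsilon$. The comparison is with all $\bb$-agnostic algorithms. Theorem~\ref{thm:sharp} shows that Theorem~\ref{thm:main} is sharp up to a constant for Walsh and Pauli measurements, at every accuracy and against every sampling distribution.

\subsubsection{Techniques}
Like~\cite{Bou14,HR16}, we split the sampled entries of $\bff$ into layers by magnitude and give a short description of each layer. Those proofs charge a full entropy budget to every layer. We produce all the descriptions by \emph{one} run of mirror descent at increasing precision, so that the layers share one budget. This removes a logarithm.

Several ingredients are known. Covering numbers were derived from mistake bounds by Zhang~\cite{Zha02}. The width in Eqn.~(\ref{eq:width}) is a martingale type constant, and its link to smooth potentials is due to Pisier~\cite{Pis75}; see~\cite{SST11} for mirror descent. A budget shared across scales also appears in chaining bounds for uniformly convex bodies~\cite{GMPT08,vH18}. The change of measure in Step~4 below is the PAC-Bayesian argument, which was combined with chaining in~\cite{AB07}. The subspace examples in Theorem~\ref{thm:sharp} come from~\cite{BLLMR23}.

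\section{Constrained Linear Regression}\label{sec:reg}

All our coresets come from the following procedure.

\begin{framed}
\noindent\textbf{Algorithm 1: Row sampling.}\\
\textbf{Input:} positive probabilities $p_1,\dots,p_n$ and a size $r$.\\
\textbf{Output:} $\bS\in\R^{r\times n}$ and $\bD\in\R^{r\times r}$.
\begin{enumerate}
\item Draw $i_1,\dots,i_r$ independently from $p$.
\item Set row $j$ of $\bS$ to $\be_{i_j}^{\top}$, and set $\bD_{jj}=(rp_{i_j})^{-1/2}$.
\end{enumerate}
\end{framed}

\begin{theorem}\label{thm:reg}
Let $\bA$, $\cD$ and $\Delta\ge0$ be arbitrary, and let $w$ and $K$ be the parameters of $\cF(\cD,\Delta)$ and $p$. For each fixed $\bb$, the output of Algorithm~1 satisfies Eqn.~(\ref{eq:goal}) with probability at least $0.9$ if $r\ge CK/\epsilon^2$. If $\cD$ is convex, then $r\ge C(K+w^2/\epsilon)$ suffices.
\end{theorem}

Choosing $p$ with $w^2\le2k_*$ and using $\sigma\le w^2$ gives the first two rows of Table~\ref{tab:1}. The proof rests on a bound for the \emph{distortion}
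\[
\Gamma=\sup_{\bff\in\cF}\Big|\,\|\bD\bS\bff\|^2-\|\bff\|^2\Big| .
\]

\begin{theorem}[Row sampling for arbitrary sets]\label{thm:main}
For every subset $\cF$ of the unit ball of $\R^n$ and every $p$, Algorithm~1 satisfies
\[
\E\,\Gamma\le C\big(\sqrt{K/r}+K/r\big).
\]
Moreover, $\Gamma\le\epsilon$ with probability at least $1-\delta$ if $r\ge C\epsilon^{-2}(K+\sigma\log(2/\delta))$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Let $\bv=\bb-\bA\bx_{opt}$, so that $\|\bv\|^2=\OPT$, and let
\[
\nu=\sup_{\bff\in\cF}\big|(\bD\bS\bv)\cdot(\bD\bS\bff)-\bv\cdot\bff\big| .
\]
By (F1) and Eqn.~(\ref{eq:width}),
\[
\E\,\nu\le\frac{2w}{r}\,\E\Big(\sum_jv_{i_j}^2/p_{i_j}\Big)^{1/2}\le\frac{2w\|\bv\|}{\sqrt r}.
\]
So, with probability at least $0.9$, both $\Gamma\le20\,\E\,\Gamma$ and $\nu\le40w\|\bv\|/\sqrt r$.

Put $\bg=\bA(\tilde\bx_{opt}-\bx_{opt})$ and $\rho^2=\|\bg\|^2+\Delta$. We may assume $\rho>0$, and then $\bg/\rho\in\cF$. The excess loss is $X=\|\bg\|^2-2\bv\cdot\bg$. Optimality of $\tilde\bx_{opt}$ on the coreset gives $\|\bD\bS\bg\|^2-2(\bD\bS\bv)\cdot(\bD\bS\bg)\le0$. Hence
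\[
X\le\Gamma\rho^2+2\nu\rho .
\]
For arbitrary $\cD$, the triangle inequality gives $\|\bg\|^2\le4\,\OPT+2X$. Our choice of $r$ ensures $\Gamma\le\epsilon/20$ and $\nu\le\epsilon\|\bv\|/20$. Thus $X\le\frac{\epsilon}{20}(9\,\OPT+4X+2\Delta)$, which implies Eqn.~(\ref{eq:goal}).

For convex $\cD$, optimality of $\bx_{opt}$ gives $\bv\cdot\bg\le0$, so $\rho^2\le X+\Delta$. Our choice of $r$ ensures $\Gamma\le1/4$ and $8\nu^2\le\epsilon\,\OPT$. Thus $X\le\rho^2/2+4\nu^2$, and so $X\le\Delta+\epsilon\,\OPT$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We need two lemmas. The first turns the width into a potential for mirror descent.

\begin{lemma}\label{lem:pot}
There is a convex function $\psi:\R^n\to\R$ with $\psi(0)=0$ and $\psi\ge h-w^2$ such that, for every $\by$, every subgradient $\bg$ of $\psi$ at $\by$, every $i$ and every real $\eta$,
\[
\psi(\by+\eta\bu_i)\le\psi(\by)+\eta\,\bg\cdot\bu_i+\eta^2/2 .
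\]
\end{lemma}

\begin{proof}
Let $\psi_0(\by)=\sup_{\bm}\,[\E\,h(\by+\bm)-V(\bm)/4]$, with the supremum over all adaptive sums. This function is convex. Since $w\sqrt V-V/4\le w^2$, it satisfies $h\le\psi_0\le h+w^2$. Put $\psi=\psi_0-\psi_0(0)$.

An adaptive sum may begin with the term $\xi_1\eta\bu_i$ and then continue in a way that depends on $\xi_1$. Therefore
\[
\tfrac12\psi(\by+\eta\bu_i)+\tfrac12\psi(\by-\eta\bu_i)-\eta^2/4\le\psi(\by).
\]
Now use $\psi(\by-\eta\bu_i)\ge\psi(\by)-\eta\,\bg\cdot\bu_i$.
\end{proof}

\begin{lemma}\label{lem:signs}
Fix $\bv_1,\dots,\bv_r\in\{\bu_1,\dots,\bu_n\}$, and let $R^2=\sup_{\bff\in\cF}\sum_j(\bff\cdot\bv_j)^2$. Then
\[
\E\sup_{\bff\in\cF}\Big|\sum_{j=1}^r\xi_j(\bff\cdot\bv_j)^2\Big|\le C\sqrt{K(r+R^2)} .
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\bv_j=\bu_{i_j}$. Then $\|\bD\bS\bff\|^2=\frac1r\sum_j(\bff\cdot\bv_j)^2$ has mean $\|\bff\|^2\le1$, and $R^2\le r(1+\Gamma)$. By (F1), Lemma~\ref{lem:signs} and Jensen's inequality,
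\[
\E\,\Gamma\le C\sqrt{K/r}\,\sqrt{2+\E\,\Gamma}.
\]
Solving for $\E\,\Gamma$ gives the first claim. The variables $(\bff\cdot\bv_j)^2$ lie in $[0,\sigma]$ and have mean at most $1$, so the second claim follows from (F3).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:signs}]
Write $z_j=\bff\cdot\bv_j$, so that $|z_j|\le\sqrt\sigma$.

\medskip\noindent\emph{Step 1: layers.}
Let $J\ge0$ be the least integer with $B:=2^J\ge\sqrt\sigma$, and let $\theta_l=B2^{-l}$. For $|z|\le B$,
\[
z^2=\min(z^2,1)+\sum_{l=0}^{J-1}\varphi_l(z),\qquad
\varphi_l(z)=\min(z^2,\theta_l^2)-\min(z^2,\theta_l^2/4).
\]
The function $\min(z^2,1)$ is $2$-Lipschitz. By (F2) and Eqn.~(\ref{eq:width}), it contributes at most $4w\sqrt r$. This finishes the proof if $J=0$. Assume from now on that $J\ge1$, so that $B\le2w$ and $w^2J\le CK$. Each $\varphi_l$ is $2\theta_l$-Lipschitz, takes values in $[0,\theta_l^2]$, and vanishes for $|z|\le\theta_l/2$.

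\medskip\noindent\emph{Step 2: a short random description of $\bff$.}
Fix a subgradient $\bg(\by)$ of $\psi$ at each point $\by$. The following procedure knows $\bff$ and does not see the signs $\xi_j$. Its state is a vector $\by$, initially $0$, and its prediction of $z_j$ is $\hat z_j=\bg(\by)\cdot\bv_j$. A \emph{stage} with parameters $(\gamma,\beta)$ repeats the following update while more than $\beta r$ indices have $|z_j-\hat z_j|>\gamma$:
\begin{quote}
Choose one such $j$ uniformly at random, and add $\gamma\operatorname{sign}(z_j-\hat z_j)\,\bv_j$ to $\by$.
\end{quote}
The quantity $\psi(\by)-\bff\cdot\by+w^2$ is nonnegative and starts at $w^2$. By Lemma~\ref{lem:pot}, each update lowers it by at least $\gamma^2/2$. Hence, along any sequence of stages,
\begin{equation}\label{eq:budget}
\sum_{\text{updates}}\gamma^2\le2w^2 .
\end{equation}
In particular every stage ends. At its end, at most $\beta r$ indices are predicted with error above $\gamma$; call them \emph{exceptional}.

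For $0\le l<J$ and $q\ge0$, stage $(l,q)$ has parameters
\[
\gamma_{l,q}=\theta_l2^{-q-4},\qquad\beta_q=16^{-q}B^{-2}.
\]
The \emph{main run} performs stages $(0,0),(1,0),\dots,(J-1,0)$ in this order. For each $l$, a \emph{branch} starts from a copy of the state at the end of stage $(l,0)$ and performs stages $(l,1),(l,2),\dots$.

Record the history from $\by=0$ to the end of stage $(l,q)$ as a word $\omega_{l,q}$. It has one letter $(j,\pm)$ for each update and one end mark for each of its $l+q+1$ stages. Give each letter $(j,\pm)$ weight $1/(4r)$, and give the end mark weight $1/2$. Products of weights define a probability distribution $\pi_{l,q}$ on the words that stop at their $(l+q+1)$st end mark. This distribution does not depend on $\bff$.

Let $H_{l,q}$ be the relative entropy of the law of $\omega_{l,q}$ with respect to $\pi_{l,q}$. An update chooses its letter with probability at most $1/(\beta r)$, so it adds at most $\log(4/\beta)$ to the log-likelihood ratio. An end mark adds $\log2$. If $n_m$ is the expected number of updates in stage $(m,0)$, then
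\[
H_{l,0}\le l+1+\log(4B^2)\sum_{m\le l}n_m .
\]
We have $\sum_{l\ge m}\theta_l^2\le\frac43\theta_m^2$ and $\theta_m=16\gamma_{m,0}$. Applying Eqn.~(\ref{eq:budget}) \emph{once}, to the whole main run, gives
\begin{equation}\label{eq:H0}
\sum_l\theta_l^2H_{l,0}\le2B^2+C\log(4B^2)\sum_m\gamma_{m,0}^2n_m\le CK .
\end{equation}
For $q\ge1$, every update recorded in $\omega_{l,q}$ has $\gamma\ge\gamma_{l,q}$ and $\beta\ge\beta_q$. There are at most $2w^2/\gamma_{l,q}^2$ of them, so
\begin{equation}\label{eq:Hq}
\theta_l^2H_{l,q}\le\theta_l^2(l+q+1)+C4^qw^2\log(4/\beta_q)\le Cq4^qK .
\end{equation}

\medskip\noindent\emph{Step 3: covering each layer.}
Let $\hat z^{\,l,q}_j$ be the predictions at the end of stage $(l,q)$, and let $\tau_{l,q}=\theta_l/2-4\gamma_{l,q}$. Define disjoint sets $I_{l,0},I_{l,1},\dots$ by
\[
I_{l,q}=\big\{j:|\hat z^{\,l,q}_j|>\tau_{l,q}\big\}\setminus(I_{l,0}\cup\dots\cup I_{l,q-1}).
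\]
The set $I_{l,q}$ is determined by $\omega_{l,q}$, without reference to $\bff$. The same rule assigns a set $I(\omega)$ to every word in the support of $\pi_{l,q}$.

Once $\beta_qr<1$, no index is exceptional. Hence every $j$ with $\varphi_l(z_j)\ne0$ belongs to some $I_{l,q}$.

An index in $I_{l,0}$ is exceptional or has $|z_j|>\theta_l/8$. So $|I_{l,0}|\le N_{l,0}:=\beta_0r+\#\{j:|z_j|>\theta_l/8\}$, and summing geometric series gives
\begin{equation}\label{eq:N0}
\sum_l\theta_l^2N_{l,0}\le C\Big(r+\sum_jz_j^2\Big)\le C(r+R^2).
\end{equation}
For $q\ge1$ we have $\tau_{l,q}-\tau_{l,q-1}=4\gamma_{l,q}>\gamma_{l,q}+\gamma_{l,q-1}$. So an index in $I_{l,q}$ is exceptional in stage $(l,q)$ or in stage $(l,q-1)$. Thus $|I_{l,q}|\le N_{l,q}:=2\beta_{q-1}r$, and
\begin{equation}\label{eq:Nq}
\theta_l\sqrt{N_{l,q}}\le C2^{-l}4^{-q}\sqrt r .
\end{equation}

\medskip\noindent\emph{Step 4: change of measure.}
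Fix $(l,q)$ and a word $\omega$, and let $I=I(\omega)$. Put
\[
Z(\omega)=\sup_{\bff'\in\cF}\Big|\sum_{j\in I}\xi_j\varphi_l(\bff'\cdot\bv_j)\Big|,\qquad
\zeta(\omega)=\frac{\big(Z(\omega)-4\theta_lw\sqrt{|I|}\big)_+}{\theta_l^2\sqrt{|I|}},
\]
with $\zeta(\omega)=0$ if $I$ is empty. By (F2) and Eqn.~(\ref{eq:width}), $\E_\xi Z(\omega)\le4\theta_lw\sqrt{|I|}$. Changing one sign changes $Z(\omega)$ by at most $2\theta_l^2$. By (F3), $\Pr[\zeta(\omega)>u]\le e^{-u^2/2}$, and hence $\E_\xi e^{\zeta(\omega)^2/4}\le2$. Therefore
\[
W_{l,q}=\log\sum_\omega\pi_{l,q}(\omega)\,e^{\zeta(\omega)^2/4}
\]
is a nonnegative function of the signs alone, and $\E_\xi W_{l,q}\le1$.

Now fix both the signs and $\bff$, and write $\E_\omega$ for the expectation over the procedure of Step~2. By (F4), $\E_\omega\zeta(\omega_{l,q})^2\le4(H_{l,q}+W_{l,q})$. So
\begin{equation}\label{eq:Z}
\E_\omega Z(\omega_{l,q})\le\theta_l\sqrt{N_{l,q}}\,\Big(4w+2\theta_l\sqrt{H_{l,q}+W_{l,q}}\Big).
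\end{equation}

\medskip\noindent\emph{Step 5: summation.}
By Step~3, $|\sum_j\xi_j\varphi_l(z_j)|\le\sum_qZ(\omega_{l,q})$ for every outcome of the procedure. Take $\E_\omega$, apply Eqn.~(\ref{eq:Z}), and sum over $l$. By Cauchy--Schwarz and Eqns.~(\ref{eq:H0}) and~(\ref{eq:N0}), the terms with $q=0$ add up to at most
\[
C\sqrt{r+R^2}\,\Big(w^2J+K+\sum_l\theta_l^2W_{l,0}\Big)^{1/2}.
\]
By Eqns.~(\ref{eq:Hq}) and~(\ref{eq:Nq}), the terms with $q\ge1$ add up to at most
\[
C\sqrt r\sum_l\sum_{q\ge1}2^{-l}4^{-q}\Big(2^q\sqrt{qK}+B\sqrt{W_{l,q}}\Big).
\]
Neither bound depends on $\bff$. Since $\E_\xi W_{l,q}\le1$, $B^2\le CK$ and $w^2J\le CK$, both have expectation at most $C\sqrt{K(r+R^2)}$.
\end{proof}

\section{Sparse and Low-Rank Constraints}\label{sec:ex}

We treat vectors and matrices together. In \emph{trace regression} the unknown is a Hermitian $N\times N$ matrix $\bX$, and the $i$th fitted value is $\tr(\bA_i\bX)$ for a given Hermitian $\bA_i$. We write $\bA\bX$ for the vector of fitted values. Ordinary regression is the case of real diagonal matrices, with $N=d$. There the rank is the sparsity, the nuclear norm $\|\cdot\|_*$ is the $\ell_1$ norm, and the spectral norm $\|\cdot\|_{\rm op}$ is the $\ell_\infty$ norm.

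\begin{theorem}\label{thm:ex}
Let $\mu=\sum_i\|\bA_i\|_{\rm op}^2$ and $p_i=\|\bA_i\|_{\rm op}^2/\mu$. Algorithm~1 achieves Eqn.~(\ref{eq:goal}) with probability at least $0.9$ in each of the following cases.
\begin{enumerate}
\item[(a)] $\cD$ is convex, $\|\bX\|_*\le R$ on $\cD$, $\Delta>0$, and $r\ge C\kappa\log(2N)\,(\log(2+\kappa)+1/\epsilon)$, where $\kappa=\mu R^2/\Delta$.
\item[(b)] Every matrix in $\cD$ has rank at most $s\le N$, $\|\bA\mathbf Z\|\ge\|\mathbf Z\|_{\rm F}$ for all $\mathbf Z\in\cD-\cD$, $\Delta=0$, and $r\ge C\epsilon^{-2}\mu s\log(2\mu s)\log(2N/s)$.
\end{enumerate}
\end{theorem}

For example, let $\bA$ be the orthogonal Walsh matrix of order $d$, let $\cD$ be the unit $\ell_1$ ball, and let $\Delta$ be a constant. Then $k=d$, while the coreset has $O(\log d/\epsilon)$ rows.

For $N=2^m$, the \emph{Pauli design} has $n=N^2$ rows $\bA_i=\mathbf P_i/\sqrt N$, where $\mathbf P_i$ ranges over the $m$-fold tensor products of the four Pauli matrices. These rows form an orthonormal basis of the Hermitian matrices.

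\begin{theorem}[Restricted isometries]\label{thm:rip}
Run Algorithm~1 with uniform probabilities. Each of the following holds with probability at least $1-\delta$.
\begin{enumerate}
\item[(a)] Let $\bA\in\mathbb C^{n\times d}$ have orthonormal columns and entries $|\bA_{ij}|^2\le\mu/n$, and let $1\le s\le d$. If
\[
r\ge C\epsilon^{-2}\mu s\,\big(\log(2\mu s)\log(2d/s)+\log(2/\delta)\big),
\]
then $\big|\|\bD\bS\bA\bx\|^2-\|\bx\|^2\big|\le\epsilon\|\bx\|^2$ for all $s$-sparse $\bx\in\mathbb C^d$.
\item[(b)] Let $\bA$ be the Pauli design, and let $1\le s\le N$. If
\[
r\ge C\epsilon^{-2}sN\,\big(\log N\log(2N/s)+\log(2/\delta)\big),
\]
then $\big|\|\bD\bS\bA\bX\|^2-\|\bX\|_{\rm F}^2\big|\le\epsilon\|\bX\|_{\rm F}^2$ for all Hermitian $\bX$ of rank at most $s$.
\end{enumerate}
\end{theorem}

Both theorems follow from one estimate of the width.

\begin{lemma}\label{lem:width}
Suppose that $\|\bA_i\|_{\rm op}^2\le\mu p_i$ for all $i$, and that $\cF\subseteq\{\bA\bX:\|\bX\|_*\le\lambda\sqrt s,\ \|\bX\|_{\rm F}\le\lambda\}$. Then
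\[
\sigma\le\lambda^2\mu s\qquad\text{and}\qquad w^2\le2\lambda^2\mu s\log(1+2N/s).
\]
\end{lemma}

\begin{proof}
By scaling, take $\lambda=\mu=1$. The bound on $\sigma$ is H\"older's inequality. Let
\[
\Psi(\bY)=\log\frac{\tr e^{\bY}+\tr e^{-\bY}}{2N}.
\]
If $\|\mathbf U\|_{\rm op}\le1$, then Jensen's inequality and the Golden--Thompson inequality give $\E\,\Psi(\bY+\xi\eta\mathbf U)\le\Psi(\bY)+\eta^2/2$ for all real $\eta$. For an adaptive sum $\bm$, let $\mathbf M=\sum_im_i\bA_i$, so that $\bm\cdot\bA\bX=\tr(\bX\mathbf M)$. Adding the terms one at a time gives $\E\,\Psi(\eta\mathbf M)\le\eta^2V(\bm)/2$.

We claim that, for every $\bX$ as in the statement and every Hermitian $\bY$,
\[
|\tr(\bX\bY)|/\sqrt s\le\Psi(\bY)+\log(1+2N/s).
\]
Work in an eigenbasis of $\bY$, with eigenvalues $y_j$. The diagonal $\bx$ of $\bX$ has $\alpha:=\|\bx\|_1/\sqrt s\le1$ and $\|\bx\|\le1$. Define a distribution on the $2N$ pairs $(j,\pm)$ by placing mass $|x_j|/\sqrt s$ on $(j,\operatorname{sign}y_j)$ and spreading the remaining mass $1-\alpha$ uniformly. Under it, the mean of $\pm y_j$ is at least $|\tr(\bX\bY)|/\sqrt s$. Its squared masses sum to at most $1/s+1/(2N)$. By Jensen's inequality, its relative entropy with respect to the uniform distribution is therefore at most $\log(1+2N/s)$. The claim follows from (F4).

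Hence $\E\,h(\bm)\le\sqrt s\,\big(\eta V(\bm)/2+\eta^{-1}\log(1+2N/s)\big)$ for all $\eta>0$. Optimize over $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
Apply Theorem~\ref{thm:reg} and Lemma~\ref{lem:width}. In case (a), take $s=1$ and $\lambda=2R/\sqrt\Delta$. In case (b), take $\lambda=1$ and replace $s$ by $2s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rip}]
For (b), apply Theorem~\ref{thm:main} and Lemma~\ref{lem:width} with $\lambda=1$ and $\mu=N$. For (a), view an $s$-sparse unit vector $\bx$ as a $2s$-sparse unit vector in $\R^{2d}$. The maps $\bx\mapsto\operatorname{Re}\bA\bx$ and $\bx\mapsto\operatorname{Im}\bA\bx$ are real matrices of norm at most $1$, with squared entries at most $\mu/n$. Apply Theorem~\ref{thm:main} and Lemma~\ref{lem:width} to each, with $\epsilon/2$ and $\delta/2$, and add the two estimates.
\end{proof}

\section{Lower Bounds on Coreset Size}\label{sec:lower}

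\subsection{The Constrained Rank is Necessary on Every Instance}

We allow any algorithm that picks a random set $S$ of at most $r$ rows without seeing $\bb$, reads $\bb$ on $S$, and returns a point of $\cD$ by any rule. Let $r(\epsilon)$ be the least $r$ for which some such algorithm achieves Eqn.~(\ref{eq:goal}) with probability at least $0.9$ for every $\bb$.

\begin{theorem}\label{thm:inst}
Let $\bA$ be arbitrary, let $\cD=-\cD$ be compact and convex, and let $\Delta>0$. Then $\kappa:=1+\sup_{0<\epsilon\le1}\epsilon\,r(\epsilon)$ satisfies
\[
\frac{c\,k_*}{\log^6(2n)}\le\kappa\le C\big(1+k_*\log(2+k_*)\big).
\]
\end{theorem}

The lower bound concerns the worst accuracy $\epsilon$ for the given instance. It does not assert that $k_*/\epsilon$ rows are needed at every $\epsilon$, which fails for $\epsilon<k_*/n$.

\begin{proof}
The upper bound is Theorem~\ref{thm:reg}. For the lower bound, let
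\[
\cF_0=\{\bA\bx/\sqrt\Delta:\bx\in\cD,\ \|\bA\bx\|^2\le\Delta\},
\]
and let $h$ refer to $\cF_0$. Convexity and symmetry give $\cF(\cD,\Delta)\subseteq2\cF_0$. So it suffices to find $p$ with $w(\cF_0,p)^2\le C\kappa\log^6(2n)$.

\medskip\noindent\emph{The distribution.}
Let $L=\lceil\log_2n\rceil+2$. For $0\le j\le L-2$, fix an algorithm for $\epsilon=2^{-j}$ that reads at most $\kappa2^j$ rows, and let $q_i^{(j)}$ be the probability that it reads row $i$. Take $p_i\propto1/n+\sum_jq_i^{(j)}/(\kappa2^j)$. The normalizing constant is at most $L$, so
\[
p_i\ge1/(Ln)\qquad\text{and}\qquad q_i^{(j)}\le L\kappa2^jp_i .
\]
The rows fall into $O(L)$ nonempty classes $Q=\{i:\pi\le p_i<2\pi\}$, where $\pi$ is a power of two. Fix one class. Let $g$ be the maximum of $\E\,h(\sum_{i\in Q}\xi_ic_i\be_i)$ over unit vectors $\bc$, and put $\tau=g/\sqrt\pi$. Note that $g\le1$.

\medskip\noindent\emph{Claim: $\tau^2\le CL\kappa$.}
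If $g^2<100/n$, then $\tau^2\le200L$. Otherwise let $j$ be least with $2^{-j}\le g^2/100$, and use the algorithm for that $j$. It reads each row of $Q$ with probability at most $\eta:=400L\kappa/\tau^2$. Suppose, for a contradiction, that $\sqrt\eta\le1/1280$.

For a maximizing $\bc$, let $\by=\sum_{i\in Q}\xi_ic_i\be_i$ and $\bb=(10\sqrt\Delta/g)\,\by$. Then $2^{-j}\OPT\le2^{-j}\|\bb\|^2\le\Delta$. So the algorithm must have loss at most $\OPT+2\Delta$ with probability at least $0.9$.

Let $\by_S$ agree with $\by$ on $S$ and vanish elsewhere. Let $\by'=2\by_S-\by$, which is $\by$ with the unread signs flipped. We have $\E\,h(\by_S)\le g\,\E\|\bc_S\|\le g\sqrt\eta$. By Markov's inequality and (F6), the event
\[
h(\by_S)\le g/40\qquad\text{and}\qquad\max\{h(\by),h(\by')\}\ge g/4
\]
has probability at least $9/32-1/32=1/4$. Flipping the unread signs changes neither this event nor the output $\tilde\bx$. Hence, with probability at least $1/8$, the event holds together with $(\bb-\bb_S)\cdot\bA\tilde\bx\le0$.

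In that case $h(\by)\ge g/4-2g/40=g/5$, so $\OPT\le\|\bb\|^2-4\Delta+\Delta$. Write $\|\bA\tilde\bx\|=\rho\sqrt\Delta$. Then $\bA\tilde\bx\in\max(1,\rho)\sqrt\Delta\,\cF_0$, so $\bb\cdot\bA\tilde\bx\le\max(1,\rho)\Delta/4$ and
\[
\|\bA\tilde\bx-\bb\|^2\ge\|\bb\|^2-\max(1,\rho)\Delta/2+\rho^2\Delta\ge\|\bb\|^2-\Delta/2>\OPT+2\Delta .
\]
Thus some fixed $\bb$ makes the algorithm fail with probability at least $1/8$. This contradiction proves the claim.

\medskip\noindent\emph{From fixed to adaptive sums.}
Consider the functions $i\mapsto f_i/\sqrt{p_i}$ on $Q$, for $\bff\in\cF_0$. They are bounded by $\tau$. If they shatter $v$ points with margin $\theta$, then the definition of $g$ gives $\theta v\le\tau\sqrt v$, so $v\le\tau^2/\theta^2$. By (F7), for $\tau/(2\sqrt n)\le\theta\le\tau$ they have a uniform $\theta$-cover whose size has logarithm at most $C\tau^2L^2/\theta^2$.

Use these covers at the scales $\theta=\tau2^{-l}$ to write each function as a sum of $O(L)$ increments and a remainder. The increments at scale $\theta$ are bounded by $3\theta$, and the logarithm of their number is at most $C\tau^2L^2/\theta^2$. The remainder is bounded by $\tau/\sqrt n$. By the diagonal case of Lemma~\ref{lem:width} with $s=1$, each family of increments has width at most $C\tau L$. By Cauchy--Schwarz, the remainders have width at most $\tau$. So $\E\,h(\bm)\le C\tau L^2\sqrt{V(\bm)}$ for adaptive sums supported on $Q$.

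Finally, split a general adaptive sum among the $O(L)$ classes and apply Cauchy--Schwarz. This gives $w(\cF_0,p)^2\le CL\cdot L^4\cdot L\kappa$.
\end{proof}

\subsection{Sharp Lower Bounds for Walsh and Pauli Measurements}

For $d=2^m$, the Walsh matrix has entries $(-1)^{i\cdot j}/\sqrt d$, indexed by $i,j\in\mathbb F_2^m$.

\begin{theorem}\label{thm:sharp}
Consider either of the following settings, with $m$ at least an absolute constant.
\begin{enumerate}
\item[(a)] $\cF$ is the image of the $s$-sparse unit vectors under the Walsh matrix, $4\le s\le d$, and $K_0=s\log s\log(2d/s)$.
\item[(b)] $\cF$ is the image of the Hermitian matrices of rank at most $s$ and unit Frobenius norm under the Pauli design, $2\le s\le N$, and $K_0=sN\log N\log(2N/s)$.
\end{enumerate}
For every $r\ge K_0$ and every $p$, Algorithm~1 has $\E\,\Gamma\ge c\sqrt{K_0/r}$. For uniform $p$ it has $\E\,\Gamma\le C\sqrt{K_0/r}$.
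\end{theorem}

By Jensen's inequality, $\E\,\Gamma$ does not increase with $r$. So $\Theta(K_0/\epsilon^2)$ samples are necessary and sufficient for expected distortion $\epsilon$, for all $\epsilon\le c$.

\begin{proof}
The upper bound follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:width}. In both settings the rows are indexed by a vector space over $\mathbb F_2$. We first find a family $\cU$ of subspaces of equal size, and a number $a$, with three properties.
\begin{enumerate}
\item[(i)] If $U$ belongs to $\cU$ or has index two in a member of $\cU$, then some $\bff\in\cF$ has $f_i^2=1/|U|$ on $U$ and vanishes elsewhere.
\item[(ii)] Each nonzero index lies in at most a $1/a$ fraction of $\cU$.
\item[(iii)] $a\log(|\cU|/2)\ge cK_0$.
\end{enumerate}

In setting (a), take all subspaces of codimension $t=\lfloor\log_2s\rfloor-1$, and $a=2^t$. The normalized indicator of $U^\perp$ gives (i), symmetry gives (ii), and $|\cU|\ge2^{t(m-t)}$ gives (iii).

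In setting (b), index the Pauli matrices by $\mathbb F_2^{2m}$, so that commutation is described by the symplectic form. Take all isotropic subspaces of dimension $t=m+1-\lfloor\log_2s\rfloor$, and $a=2^{2m-t}\ge sN/4$. For an isotropic $U$, the product of $(\mathbf I+\mathbf P_i)/2$ over a basis of $U$ is a projection of rank $N/|U|$, and it equals $|U|^{-1}\sum_{i\in U}\pm\mathbf P_i$. Normalizing it gives (i). The symplectic group is transitive on nonzero vectors, which gives (ii). Counting bases gives
\[
|\cU|=\prod_{i=0}^{t-1}\frac{2^{2m-i}-2^i}{2^t-2^i}\ge2^{t(m-1)/2},
\]
and (iii) follows.

For a subspace $U$, define $\bz^U\in\R^r$ by $z^U_j=\mathbf 1[i_j\in U]/(rp_{i_j}|U|)$. Let $\beta=\E_\xi\max_{U\in\cU}|\sum_j\xi_jz_j^U|$. Each $z^U_j$ has mean $1/r$, so (i) and (F1) give
\begin{equation}\label{eq:desym}
\E\,\beta\le2\,\E\,\Gamma+r^{-1/2}.
\end{equation}
We may assume $\E\,\Gamma\le1/20$. Then $\Gamma\le1/10$ with probability at least $1/2$. Fix such a sample.

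For distinct $U,U'\in\cU$, the intersection $U\cap U'$ lies in a subspace of index two in $U$. By (i), the entries of $\bz^U$ sum to at least $0.9$, and those with $i_j\in U\cap U'$ sum to at most $0.55$. The same holds for $U'$. Hence
\[
\|\bz^U-\bz^{U'}\|_1\ge0.7 .
\]
By (ii), at least half of the members of $\cU$ contain at most $2r/a$ of the nonzero sampled indices, counted with multiplicity. For two such members, $\bz^U-\bz^{U'}$ has at most $4r/a$ nonzero entries, because the index $0$ cancels.

Apply (F5) with $\eta=\sqrt{a/r}/20$. Either $C_0\beta>1/10$, or two such vectors in one translate of $C_0\beta B_1+\eta B_2$ would be at $\ell_1$ distance at most $2C_0\beta+2\eta\sqrt{4r/a}\le0.4$. In the second case the cover needs at least $|\cU|/2$ translates, so $C_0\beta\ge\eta\sqrt{\log(|\cU|/2)}$. In both cases $\beta\ge c\sqrt{K_0/r}$, by (iii) and $r\ge K_0$.

Thus $\E\,\beta\ge c\sqrt{K_0/r}$. Since $K_0$ exceeds a large constant, the term $r^{-1/2}$ in Eqn.~(\ref{eq:desym}) can be absorbed.
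\end{proof}

\section{Open problems}

The logarithm in Theorem~\ref{thm:main} is necessary for independent sampling. When $\cF$ is the unit sphere of a subspace, it can be removed by selecting rows carefully~\cite{BSS12,CP19}. Can careful selection remove it for every $\cF$? We do not know this even for sparse vectors and the Walsh matrix. Our sampling probabilities are explicit for ellipsoids and for the constraints of Section~\ref{sec:ex}, but we have no efficient method for finding a near-optimal $p$ for a general convex set. Finally, Theorem~\ref{thm:sharp} uses the many subgroups of $\mathbb F_2^m$, and it leaves open whether Fourier matrices of prime order need fewer rows.

\appendix
\section{Probability Background}

In (F1) and (F3), $X_1,\dots,X_r$ are independent and identically distributed, the suprema range over a bounded class of functions $\phi$, and $\bar\phi=\phi-\E\,\phi(X_1)$.

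\begin{description}
\item[(F1) Symmetrization {\cite[Lemma 6.3]{LT91}}.]
\[
\tfrac12\,\E\sup\Big|\sum_j\xi_j\bar\phi(X_j)\Big|\le\E\sup\Big|\sum_j\bar\phi(X_j)\Big|\le2\,\E\sup\Big|\sum_j\xi_j\phi(X_j)\Big| .
\]

\item[(F2) Contraction {\cite[Theorem 4.12]{LT91}}.] If $\varphi$ is $L$-Lipschitz with $\varphi(0)=0$, and $T\subset\R^r$ is bounded, then
\[
\E\sup_{\bz\in T}\Big|\sum_j\xi_j\varphi(z_j)\Big|\le2L\,\E\sup_{\bz\in T}\Big|\sum_j\xi_jz_j\Big| .
\]

\item[(F3) Concentration {\cite[Chapters 6 and 12]{BLM13}}.] If $Z$ is a function of $m$ independent signs, and changing one sign changes $Z$ by at most $a$, then $\Pr[Z-\E Z>u]\le\exp(-2u^2/(ma^2))$. If every $\phi$ takes values in $[0,\sigma]$ and has mean at most $1$, then $\Gamma=\frac1r\sup|\sum_j\bar\phi(X_j)|$ satisfies, with probability at least $1-\delta$,
\[
\Gamma\le2\,\E\,\Gamma+C\sqrt{\sigma\log(2/\delta)/r}+C\sigma\log(2/\delta)/r .
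\]

\item[(F4) Change of measure {\cite[Chapter 4]{BLM13}}.] For distributions $\rho$ and $\pi$ on a countable set and a bounded function $\phi$, we have $\E_\rho\phi\le\E_\rho\log(\rho/\pi)+\log\E_\pi e^\phi$.

\item[(F5) Talagrand's minoration for signs {\cite[Section 4.5]{LT91}}.] There is an absolute constant $C_0$ with the following property. Let $T\subset\R^r$ be finite, let $\beta=\E\max_{\bz\in T}|\sum_j\xi_jz_j|$, and let $\eta>0$. Then $T$ is covered by at most $\exp(C_0^2\beta^2/\eta^2)$ translates of $C_0\beta B_1+\eta B_2$, where $B_1$ and $B_2$ are the unit balls of $\ell_1$ and $\ell_2$.

\item[(F6) Khinchin--Kahane {\cite{LO94}}.] For a seminorm $h$ and fixed vectors $\bz_i$, the variable $Z=h(\sum_i\xi_i\bz_i)$ satisfies $\E Z^2\le2(\E Z)^2$. By the Paley--Zygmund inequality, $\Pr[Z\ge\E Z/4]\ge9/32$.

\item[(F7) Uniform covers {\cite[Theorem 12.8]{AB99}}.] A class of functions \emph{shatters} a set with margin $\theta$ if there are thresholds $t_i$ such that every sign pattern $(s_i)$ on the set is realized by a function $\phi$ with $s_i(\phi(i)-t_i)\ge\theta$. Let $0<\theta\le\tau$. Suppose that a class of functions on at most $n$ points is bounded by $\tau$ and shatters no more than $v$ points with margin $\theta/4$. Then it has a $\theta$-cover in the uniform norm whose size has logarithm at most $C(1+v)\log^2(2n\tau/\theta)$.
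\end{description}

\end{document}
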